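\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Qn}[1]{\mathbf{Q}_{p,#1}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Bp}{\mathbf{B}^+}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\dpar}[1]{(\!( #1 )\!)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\geq}{\geqslant}
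\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{ques}{Question}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title[Sen weights in characteristic $p$]{Sen weights of Galois
representations with coefficients in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field. We attach a Sen polynomial to every continuous
representation of $G_K$ over a ring of characteristic $p$ such as
$\Fp\dcroc{T}$. Its $i$-th coefficient is a section of $\OO(i)$ on the
Fargues--Fontaine curve of the coefficients, and it is the limit of the
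rescaled Sen polynomials of nearby representations in characteristic zero.
We prove that it is trivial exactly when the representation is finitely
ramified, and exactly when the representation lies on the special fibre of a
crystalline deformation ring. Mod $p$ local deformation spaces therefore
carry a Hitchin map, whose zero fibre is cut out by the reduced Emerton--Gee
stack. We prove that this map is surjective.
\end{abstract}

\subjclass[2020]{11F80; 11S15; 11S20; 14G45}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\Qp$, with absolute Galois
group $G_K$. A continuous representation of $G_K$ over a $\Qp$-Banach algebra
has a Sen polynomial, whose roots are its generalized Hodge--Tate weights
(\cite{S80}, \cite{S88}). The definition involves a logarithm and a division
by a large power of $p$. On the generic fibre of a deformation ring the
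coefficients of this polynomial are usually unbounded (see the introduction
of \cite{DPS}), so they cannot be reduced mod $p$. Yet representations over
rings like $\Fp\dcroc{T}$ fill the special fibres of deformation spaces, and
they occur at the boundary of eigenvarieties.

\begin{ques}
Does a representation $G_K \to \GL_n(\Fp\dcroc{T})$ have Hodge--Tate weights?
If it does, what does their vanishing mean?
\end{ques}

Sen's theory has two halves: one first decompletes, and then differentiates
the action of the cyclotomic Galois group. Berger and Rozensztajn \cite{BR22}
found the characteristic $p$ form of the first half, in which super-H\"older
vectors take the place of locally analytic vectors. For decompletion and
locally analytic representations with coefficients in positive or mixed
characteristic, see also Bellovin \cite{Bel}, Porat \cite{Por} and Hauck
\cite{Hau}. We know of no counterpart of the second half. Here we construct
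the Sen polynomial.

The case of characters shows where it should live. Let $F$ be a complete
algebraically closed nonarchimedean field of characteristic $p$. The natural
weight of a character that sends a generator of $\Zp$ to $1+T \in \OO_F$ is
$\log[1+T]$. This belongs to $\Bp(\OO_F)^{\phi=p}$, where $\Bp$ is the period
ring of Fargues and Fontaine, built from the \emph{coefficients}. We recall
$\Bp(R)$ for more general rings $R$ in \S\ref{subcons}. If $P(Y)$ is monic of
degree $n$, let $t*P = t^nP(Y/t)$, so that the roots are multiplied by $t$.

\begin{thA}
Let $R$ be an $\Fp$-algebra, with the adic topology of a finitely generated
ideal. A continuous representation $\rho : G_K \to \GL_n(R)$ has a canonical
Sen polynomial
\[ P_\rho = Y^n + a_1Y^{n-1} + \dots + a_n, \qquad
a_i \in K \otimes_{\Qp} \Bp(R)^{\phi=p^i}. \]
It is compatible with base change, restriction, direct sums and tensor
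products. If $R=\OO_F$, if $F^\sharp$ is an untilt of $F$, and if
$\rho'_j : G_K \to \GL_n(\OO_{F^\sharp})$ is congruent to $\phi^{-j}(\rho)$
mod $p$, then
\[ \theta_{F^\sharp}(P_\rho) =
\lim_{j \to \infty} p^j * P^{\mathrm{Sen}}_{\rho'_j}. \]
\end{thA}

In characteristic zero, Sen proved that his operator vanishes if and only if
inertia has finite image. In characteristic $p$, the right condition is that
$\rho$ be \emph{finitely ramified}, which means trivial on some upper
ramification subgroup. Our main result is the following.

\begin{thB}
Let $R \subset \OO_F$ be a complete noetherian local domain with finite and
large enough residue field, and let $\rho : G_K \to \GL_n(R)$ be continuous.
The following are equivalent.
\begin{enumerate}
\item The Sen polynomial of $\rho$ over $\OO_F$ is $Y^n$.
\item The representation $\rho$ is finitely ramified.
\item The representation $\rho$ factors through a crystalline deformation
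ring.
\end{enumerate}
\end{thB}

For odd $p$, the implication (3)$\Rightarrow$(2) is contained in the
ramification bounds of Caruso and Liu \cite{CL11}. We deduce
(2)$\Rightarrow$(3) from the work of Emerton and Gee \cite{EG23}. The heart
of the theorem is (1)$\Rightarrow$(2).

Theorem A rests on a congruence, proved by counting necklaces, which shows
that large Sen weights are approximately determined by the representation
mod $p$. For theorem B, we use the decompletion theorem of \cite{BR22} and a
quantitative form of Frobenius descent.

The polynomial $P_\rho$ is the equation of a spectral curve in the total
space of $\OO(1)$ over the Fargues--Fontaine curve. Such equations form a
Banach--Colmez space of dimension $[K:\Qp]\,n(n+1)/2$. We may therefore view
$\rho \mapsto P_\rho$ as a Hitchin map, and theorem B identifies its
nilpotent cone. The following application shows that this map has the
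expected size.

\begin{thC}
Let $\rho$ be a representation of $G_K$ of rank $n$ over a complete
noetherian local $\Fp$-algebra $R$ with finite residue field. The finitely
ramified locus $Z \subset \Spec R$ is closed, and
\[ \dim R \leq \dim Z + [K:\Qp]\,n(n+1)/2. \]
If equality holds, then the Hitchin map is surjective. This is the case for
every irreducible component of the special fibre of a framed deformation
ring.
\end{thC}

The inequality applies to arbitrary families. For the universal one, it gives
a new proof of the theorem of B\"ockle, Iyengar and Pa\v{s}k\=unas
\cite{BIP} that local deformation rings are complete intersections of the
expected dimension. We also prove that a flat family in characteristic zero
has bounded Sen weights if and only if its reduced special fibre is finitely
ramified.

\section{Sen theory modulo $p$}

This section attaches an approximate Sen polynomial to a representation over
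$A/p$, where $A$ is a $p$-adic ring. We follow the Tate--Sen method of
\cite{BC08}, but with constants that tend to zero as we go up the cyclotomic
tower.

\subsection{Cyclotomic towers}

Let $G = \Gal(\overline{\mathbf{Q}}_p/\Qp)$, with its upper ramification
subgroups $G^u$, and let $C$ be the completion of $\overline{\mathbf{Q}}_p$.
Let $(\zeta_N)$ be a compatible system of primitive $p^N$-th roots of unity,
and write $\Qn{N} = \Qp(\zeta_N)$ and $e_N = (p-1)p^{N-1}$. The cyclotomic
character $\chi$ maps $G^u$ onto $1+p^{\lceil u \rceil}\Zp$ for $u>0$. If
$L/\Qp$ is finite, let $L_N = L(\zeta_N)$, let $L_\infty = \cup_N L_N$, and
let $H_L = \Gal(\overline{\mathbf{Q}}_p/L_\infty)$.

\begin{lemm}\label{ram}
Let $2 \leq k \leq N$ and $\eta = p^{k-1}/e_N$. Let $L' \supset \Qn{N}$ be a
finite Galois extension of $\Qp$ with group $\cG$, such that $\cG^u$ injects
into $\cG' = \Gal(\Qn{N}/\Qp)$ for $u>k-1$. Then the different of
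$L'/\Qn{N}$ has valuation $\leq \eta$, and $v_p(g(x)/x-1) > \eta$ for all
$g \in G^k$ and $x \in L'^\times$.
\end{lemm}

\begin{proof}
The valuation of the different is
$\int_{-1}^\infty (|\cG'^u|^{-1} - |\cG^u|^{-1})\,du$. The integrand vanishes
for $u>k-1$, and
$\int_{-1}^{k-1} |\cG'^u|^{-1}du = 1/e_N + \sum_{j=1}^{k-1}p^{j-N} = \eta$.
Passing to the lower numbering gives
$v_p(g(x)/x-1) \geq \int_0^k |\cG^u|^{-1}du >
\int_{k-1}^k |\cG^u|^{-1}du = p^{k-N} \geq \eta$.
\end{proof}

A \emph{base} is a pair $(L,k)$, where $k \geq 2$ and $L$ is a finite Galois
extension of $\Qp$ that contains $K(\zeta_k)$ and is fixed by $G^u$ for
$u>k-1$. Any finite extension of $K$ is contained in a base. Lemma \ref{ram}
applies to $L_N$ for all $N \geq k$, and $\chi$ identifies
$\Gal(L_\infty/L)$ with $1+p^k\Zp$. Let $\gamma$ be the generator with
$\chi(\gamma) = \exp(p^k)$. It lifts to $G^k$.

If $M \geq N$, then the different of $L_N/\Qn{N}$ multiplies $\OO_{L_M}$ into
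$\OO_{L_N}[\zeta_M]$. Take $N=k$, so that $\eta \leq 1$. Since the trace of
$\OO_L[\zeta_{k+j}]$ is $p^j\OO_L$, we get
\begin{equation}\label{trace}
v_p(\Tr_{L_{k+j}/L}(x)) \geq v_p(x) + j - 2 \qquad (x \in L_{k+j}).
\end{equation}

\subsection{Tate traces with small constants}

Let $A$ be a flat and $p$-adically complete $\Zp$-algebra. It is
topologically free over $\Zp$. Let $\Lambda^0 = A \hot_{\Zp} \OO_C$ and
$\Lambda = \Lambda^0[1/p]$, with $G$ acting on the second factor.

\begin{defi}
A \emph{setting} consists of a base $(L,k)$, an integer $N \geq k$, and a
ring $\Lambda^+ = \Lambda^0[w_1/c_1,\dots,w_s/c_s]$, where $w_i \in A$ and
$c_i \in \Qn{N}$ satisfy $w_i^{p^{m_i}} \in pA$ and $v_p(c_i) = p^{-m_i}$ for
some integers $m_i \geq 0$.
\end{defi}

Fix a setting. The ring $\Lambda^+$ is stable under $G$, and
$\Lambda^0 \subset \Lambda^+ \subset p^{-s}\Lambda^0$. Let
$v(x) = \sup\{v_p(c) : c \in C,\ x \in c\Lambda^+\}$, so that
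$v(xy) \geq v(x)+v(y)$. We extend $v$ to matrices and polynomials by taking
the minimum, and write $x \equiv_\delta y$ if $v(x-y) \geq \delta$. Let
\[ \Lambda_N = A \otimes_{\Zp} L_N, \qquad \Lambda_\infty = \Lambda^{H_L},
\qquad \kappa = 4p^{k-N}. \]

Tate proved (\S3.2 of \cite{T67}) that if $L'/L_\infty$ is finite Galois and
$\eps>0$, then there is $t \in L'$ of trace $1$ with $v_p(t)>-\eps$. We call
$\sum_{\tau \in \Gal(L'/L_\infty)}\tau(tx)$ an \emph{average} of
$x \in A \otimes L'$.

\begin{lemm}\label{aver}
If $x \in \Lambda$ satisfies $\tau(x) \equiv_\delta x$ for all
$\tau \in H_L$, and $\eps>0$, then there is $x' \in \Lambda_\infty$ with
$x' \equiv_{\delta-\eps} x$.
\end{lemm}

\begin{proof}
Approximate $x$ by an element of some $A \otimes L'$, and take an average.
\end{proof}

The computation in the next proof is adapted from \cite{CC98}.

\begin{prop}\label{tate}
There is a $\Lambda_N$-linear and $\gamma$-equivariant projection
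$T : \Lambda_\infty \to \Lambda_N$ such that every $x \in \Lambda_\infty$ has
a unique expression $x = T(x) + (1-\gamma)y$ with $T(y)=0$. We have
$v(y) \geq v(x)-\kappa$, and hence $v(T(x)) \geq v(x)-\kappa$.
\end{prop}

\begin{proof}
Let $S = (A \otimes \OO_{L_N})[w_1/c_1,\dots,w_s/c_s]$ and
$S_M = S[\zeta_M]$. The closure of $\cup_M S_M$ is
\[ S_\infty = S \oplus \widehat{\bigoplus}_{M \geq N,\ 0<j<p}\
\zeta_{M+1}^j S_M, \]
and we let $T$ be the projection on $S[1/p]$. Take $\varpi \in \Qn{N}$ of
valuation $\eta = p^{k-1}/e_N$. An element of
$\Lambda^+ \cap \Lambda_\infty$ is a limit of averages that lie in
$\varpi^{-1}S\cdot\OO_{L_\infty}$. By lemma \ref{ram}, it follows that
$S_\infty \subset \Lambda^+ \cap \Lambda_\infty \subset \varpi^{-2}S_\infty$.

Let $\zeta = \zeta_{M+1}^j$ and $\xi = \gamma(\zeta)/\zeta$, so that
$v_p(\xi-1) = p^{k-1}/e_M \leq \eta$. We have
\[ (\gamma-1)(\zeta x) = (\xi-1)\,\zeta \cdot
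\Big(x + \frac{\xi}{\xi-1}(\gamma-1)x\Big). \]
Let $\mathfrak{n}$ be the ideal of $\OO_{L_N}[\zeta_M]$ generated by
uniformizers of $L_N$ and of $\Qn{M}$. By lemma \ref{ram}, any product $x$ of
elements of $A$, $L_N$ and $\Qn{M}$ satisfies
$(\gamma-1)x \in (\xi-1)\mathfrak{n}x$. Hence $(\gamma-1)/(\xi-1)$ maps
$c\,\mathfrak{n}^aS_M$ into $c\,\mathfrak{n}^{a+1}S_M$ for all
$c \in \Qn{N}^\times$ and $a \geq 0$. It follows that $\gamma-1$ is a
bijection from $c\zeta S_M$ to $(\xi-1)c\zeta S_M$. So $\gamma-1$ is
bijective on $\ker T$, and its inverse maps $cS_\infty \cap \ker T$ into
$c\varpi^{-1}S_\infty$.

Given $x \neq 0$, choose $c$ with $x \in c\Lambda^+$ and
$v_p(c) \geq v(x)-\eta$. Then $y \in c\varpi^{-3}S_\infty$, and
$4\eta \leq \kappa$.
\end{proof}

\begin{lemm}\label{decomp}
If $u \in \M_n(\Lambda_\infty)$ and $v(u-1) \geq \beta \geq 3\kappa$, then
there is $b \in \M_n(\Lambda_\infty)$ with $v(b-1) \geq \beta-\kappa$ and
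$b^{-1}u\gamma(b) \in \M_n(\Lambda_N)$.
\end{lemm}

\begin{proof}
Suppose that $u = u_1+u_2$, with $u_1 \in \M_n(\Lambda_N)$,
$v(u_1-1) \geq 2\kappa$ and $v(u_2) \geq \beta$. Write
$u_2 = T(u_2)+(1-\gamma)y$. Then
$(1+y)^{-1}u\,\gamma(1+y) \equiv_{\beta+\kappa} u_1+T(u_2)$. Start with
$u_1=1$ and iterate.
\end{proof}

\subsection{A congruence for twisted norms}

If two integral matrices are congruent mod $p$, then the traces of their
$p^l$-th powers are congruent mod $p^{l+1}$. We need a twisted form of this
classical fact, and the usual proof by necklaces carries over.

\begin{prop}\label{neck}
Let $S$ be a commutative ring, with an ultrametric valuation $v$ such that
$v(xy) \geq v(x)+v(y)$, and an isometric automorphism $\gamma$ such that
$\gamma^{p^l}=1$. Suppose that
$v(\sum_{i<p^j}\gamma^i x) \geq v(x)+j-c$ whenever $j \leq l$ and
$\gamma^{p^j}x=x$. For $u \in \M_n(S)$, let
\[ \Nm(u) = u\cdot\gamma(u)\cdots\gamma^{p^l-1}(u). \]
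If $v(u) \geq 0$ and $v(u'-u) \geq \delta>0$, then
\[ v\big(\det(Y-\Nm(u')) - \det(Y-\Nm(u))\big) \geq l+\log_p\delta-c. \]
\end{prop}

\begin{proof}
Using exterior powers, we only have to compare traces. Let $w=u'-u$. The
difference of the traces is the sum, over all words
$\omega : \mathbf{Z}/p^l \to \{u,w\}$ that contain the letter $w$, of
$t(\omega) = \Tr(\omega_0\cdot\gamma(\omega_1)\cdots
\gamma^{p^l-1}(\omega_{p^l-1}))$. Applying $\gamma$ to $t(\omega)$ amounts to
rotating $\omega$. If the orbit of $\omega$ has $p^j$ elements, then
$t(\omega)$ is fixed by $\gamma^{p^j}$, and $w$ occurs at least $p^{l-j}$
times in $\omega$. The sum over this orbit therefore has valuation
$\geq \delta p^{l-j}+j-c$. Finally, $x \geq \log_p x$ for $x>0$, so that
$\delta p^{l-j} \geq \log_p\delta+l-j$.
\end{proof}

By \eqref{trace}, the proposition applies to $\Lambda_N$, with $l=N-k$ and
$c=s+2$.

\subsection{Frames}

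Let $\rb : G_K \to \GL_n(A/p)$ be a representation with open kernel. If
$0<\delta \leq 1$, then congruences $\equiv_\delta$ that involve $\rb$ make
sense.

\begin{defi}
A \emph{frame} of precision $\delta$ for $\rb$ is a pair $(b,u)$, where
$b \in \GL_n(\Lambda)$ and $u \in \M_n(\Lambda_N)$ satisfy
$v(b^{\pm1}) \geq 0$ and $v(u-1) \geq 2\kappa$, and
\[ \rb(g)g(b) \equiv_\delta b \ \text{ if } g \in H_L, \qquad
\rb(g)g(b) \equiv_\delta bu \ \text{ if } g \in G_L \text{ lifts } \gamma. \]
We let $Q_u = \det(Y-\log\Nm(u))$ and $P_u = p^{-N}*Q_u$.
\end{defi}

\begin{rema}\label{enlarge}
Consider a second setting with $L' \supset L$, $k' \geq k$,
$N'-k' \geq N-k$ and $\Lambda'^+ \supset \Lambda^+$. If
$u' = u\gamma(u)\cdots\gamma^{p^{k'-k}-1}(u)$, then $(b,u')$ is a frame in
the second setting, and $P_{u'}=P_u$. Two frames can therefore always be
compared in a common setting.
\end{rema}

\begin{prop}\label{exist}
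Suppose that $\rb \equiv_\alpha 1$ on $G_L$, with
$4\kappa \leq \alpha \leq 1/2$. Then $\rb$ has a frame of precision $1/2$. If
$\rb$ is the reduction of a continuous $\rho' : G_K \to \GL_n(A)$, then we
can choose it so that $P_u = P^{\mathrm{Sen}}_{\rho'}$.
\end{prop}

\begin{proof}
Take $L'/L_\infty$ finite Galois splitting $\rb$, and $t \in L'$ of trace $1$
with $v_p(t)>-\kappa$. Lift the values of $\rb$ to $A$, and let
$b_0 = \sum_{\tau \in \Gal(L'/L_\infty)}\tau(t)\rb(\tau)$. We have
$b_0 \equiv_{3\kappa} 1$, and $\rb(g)g(b_0) \equiv_{1-\kappa} b_0$ for
$g \in H_L$. If $g$ lifts $\gamma$, the cocycle relation shows that
$b_0^{-1}\rb(g)g(b_0)$ is fixed by $H_L$ and independent of $g$, up to
$\equiv_{1-\kappa}$. By lemma \ref{aver} it is $\equiv_{1/2}$ to a matrix
over $\Lambda_\infty$, to which we apply lemma \ref{decomp}.

For $\rho'$, repeated averaging gives $b_0 \equiv_{3\kappa} 1$ with
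$\rho'(g)g(b_0)=b_0$ for $g \in H_L$ (coro 3.2.2 of \cite{BC08}). Lemma
\ref{decomp} then gives a frame whose congruences are equalities. The columns
of $b$ span Sen's module over $\Lambda_N$, and the matrix of the Sen operator
is $p^{-N}\log\Nm(u)$. With this convention, $\chi$ has weight $1$.
\end{proof}

Let $\rb^{(p)}$ be obtained by raising the entries of $\rb$ to the $p$-th
power. The next result says that a frame, which is only defined mod
$p^\delta$, determines $Q_u$ to a far higher precision.

\begin{prop}\label{unique}
There is a constant $c=c(p,n,s,\delta)$ with the following properties. Let
$(b,u)$ and $(b',u')$ be frames of precision $\delta$ for $\rb$ and $\rb'$,
in the same setting.
\begin{enumerate}
\item We have $v(Q_u) \geq -c$.
\item If $\rb'=\rb$, then $v(Q_{u'}-Q_u) \geq N-k-c$.
\item If $\rb'=\rb^{(p)}$, then $v(Q_{u'}-p*Q_u) \geq N-k-c$.
\end{enumerate}
\end{prop}

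\begin{proof}
Prop \ref{neck}, applied to $u$ and $1$ in $\Lambda_{N+s+3}$, gives
\begin{equation}\label{nearone}
\det(Y-\Nm(u)^{p^{s+3}}) \equiv_1 (Y-1)^n.
\end{equation}
The coefficients of $\det(Y-\log(1+Z))$ are universal power series in those
of $\det(Y-Z)$. These series converge on the open unit polydisk, so they are
bounded and Lipschitz on the polydisk $v \geq 1$. This proves (1). It also
shows that in (2) and (3), it is enough to compare the characteristic
polynomial of $\Nm(u')$ with that of $\Nm(u)$ or of $\Nm(u)^p$.

We prove (2). By (1), we can assume that $\kappa \leq \delta/8$. Lemma
\ref{aver} gives $y \in \M_n(\Lambda_\infty)$ with
$y \equiv_{\delta-\kappa} b^{-1}b'$, and then
$u\gamma(y) \equiv_{\delta-\kappa} yu'$. If $z=y-T(y)$, then
$u\gamma(z) \equiv_{\delta-2\kappa} zu'$. Since $u$ and $u'$ are
$\equiv_{2\kappa}1$, prop \ref{tate} gives
\[ v(z) \geq v((1-\gamma)z)-\kappa \geq \min(v(z)+\kappa,\ \delta-3\kappa). \]
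Hence $v(z) \geq \delta/2$. The matrix $y'=T(y)$ therefore belongs to
$\GL_n(\Lambda_N)$, with $v(y'^{\pm1}) \geq 0$, and
$u' \equiv_{\delta/2} y'^{-1}u\gamma(y')$. The norm of the right-hand side is
$y'^{-1}\Nm(u)y'$, and prop \ref{neck} concludes.

We prove (3). Raising the entries of $b$ and $u$ to the $p$-th power gives a
frame for $\rb^{(p)}$, and by (2) we can assume that it is $(b',u')$. Let $r$
be an algebraic representation of $\GL_n$ over $\Fp$. In a basis of $r$, the
matrix $r(u)$ is defined up to $\equiv_1$. Choose a lift to $\Lambda_N$, and
let $\tau(r)$ be the trace of its norm. By prop \ref{neck}, $\tau(r)$ is
independent of all choices up to $\equiv_{N-k-s-2}$. Using block triangular
lifts, we see that $\tau$ is additive in exact sequences, so that it only
depends on the formal character $\operatorname{ch}_r$.

The group of formal characters is generated by tensor products of exterior
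powers of the standard representation and of $\det^{-1}$. These are defined
over $\mathbf{Z}$, so $\tau(r) \equiv \operatorname{ch}_r(\Nm(u))$ for them,
and hence for all $r$. Now let $r$ be the $i$-th exterior power of the
Frobenius twist of the standard representation. We get
$\Tr\wedge^i\Nm(u') \equiv \Tr\wedge^i(\Nm(u)^p)$.
\end{proof}

\section{The Sen polynomial in characteristic $p$}

We now pass to the limit to define $P_\rho$, and we determine when it is
trivial.

\subsection{Construction of the polynomial}\label{subcons}

Let $R$ be an $\Fp$-algebra with the $J$-adic topology, where
$J=(w_1,\dots,w_s)$. Let $R_{\mathrm{perf}}$ be its direct limit perfection,
with Frobenius $\phi$. A \emph{point} of $R$ is a flat $p$-adically complete
$\Zp$-algebra $A$, with a ring map $x : R_{\mathrm{perf}} \to A/p$ that kills
a power of $J$. Such an $x$ lifts uniquely to $W(R_{\mathrm{perf}}) \to A$.
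For $l$ large, this lift extends to the $p$-adic completion $A_l$ of
$W(R_{\mathrm{perf}})[\,[w_1]^{p^l}/p,\dots,[w_s]^{p^l}/p\,]$, which is
itself a point. Let $\Bp(R) = \varprojlim_l A_l[1/p]$.

An element $a \in \Bp(R)$ is thus the same thing as a functorial rule
$(A,x) \mapsto a(x) \in A[1/p]$, and $(\phi a)(x) = a(x\circ\phi)$. If
$R=\OO_F$, then $\Bp(R)$ is the ring $B^+$ of \cite{FF18}, each untilt of $F$
gives a point, and $\Bp(R)^{\phi=p^i}$ is the space of sections of $\OO(i)$
on the curve of $F$.

Let $\rho : G_K \to \GL_n(R)$ be continuous. Given a point $(A,x)$, let
$\rho_j = x\circ\phi^{-j}\circ\rho : G_K \to \GL_n(A/p)$. A sequence of
frames $(b_j,u_j)$, defined for $j \gg 0$, is \emph{regular} if $L$, $k$, $s$
and $\delta$ do not depend on $j$, and $N-j$ is bounded. The following
contains theorem A.

\begin{theo}\label{main1}
There is a unique $P_\rho = Y^n+a_1Y^{n-1}+\dots+a_n$, with
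$a_i \in K\otimes_{\Qp}\Bp(R)^{\phi=p^i}$, such that
$P_\rho(x) = \lim_j p^j*P_{u_j}$ for every point and every regular sequence
of frames for the $\rho_j$. It has the following properties.
\begin{enumerate}
\item It is compatible with conjugation, continuous maps $R \to R'$,
restriction to open subgroups, direct sums, and tensor products (for which
the roots are added).
\item Let $\mathfrak{a} \supset pA$ be a finitely generated ideal that is
nilpotent mod $p$. If $\rho'_j : G_K \to \GL_n(A)$ is continuous and
congruent to $\rho_j$ mod $\mathfrak{a}$ for all $j$, then
$P_\rho(x) = \lim_j p^j*P^{\mathrm{Sen}}_{\rho'_j}$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose a base such that $\rho \equiv 1 \bmod J$ on $G_L$, and $m \geq 1$ such
that $x(w_i)^{p^m}=0$ for all $i$. Define $\Lambda^+$ using lifts of the
$x(w_i^{1/p^j})$ and the exponents $m_i=j+m$, and let $N=j+m+k+4$. Prop
\ref{exist}, with $\alpha=p^{-j-m}$, gives a regular sequence of frames.

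We have $p^j*P_{u_j} = p^{j-N}*Q_{u_j}$ and $\rho_j=\rho_{j+1}^{(p)}$. By
remark \ref{enlarge} and (3) of prop \ref{unique}, the difference between two
consecutive terms of this sequence lies in $p^{j-O(1)}\Lambda^0[Y]$. The
sequence therefore converges. By (2) of prop \ref{unique}, its limit
$P_\rho(x)$ is the same for all regular sequences.

If $g \in G_K$, then $(\rho_j(g)g(b_j),g(u_j))$ is again a frame, for any
lift of $\rho_j(g)$. So $P_\rho(x)$ has coefficients in
$\Lambda^{G_K}=A\otimes_{\Zp}K$. A map $A \to A'$ takes frames to frames, so
$P_\rho(x)$ is functorial. Shifting $j$ gives
$P_\rho(x\circ\phi) = p*P_\rho(x)$, which means that $\phi(a_i)=p^ia_i$. Each
operation in (1) can be carried out on frames, and (1) follows.

For (2), add generators of $\mathfrak{a}$ to the elements defining
$\Lambda^+$. For $j \gg 0$, prop \ref{exist} gives a regular sequence of
frames for the $\rho'_j \bmod p$, with $P_{u'_j}=P^{\mathrm{Sen}}_{\rho'_j}$.
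If $\mathfrak{a}^{p^a} \subset pA$, then the $a$-fold Frobenius twist of
$\rho'_j \bmod p$ is $\rho_{j-a}$. Applying (3) of prop \ref{unique} $a$
times shows that $p^j*P_{u'_j} - p^{j-a}*P_{u_{j-a}} \to 0$.
\end{proof}

For example, let $K=\Qn{k}$, and let $\rho$ be the character of
$\Gal(K_\infty/K)$ that sends $\gamma$ to $1+T \in \Fp\dcroc{T}$. We can take
$b_j=1$ and $u_j=[1+T]^{1/p^j}$, so that $P_\rho = Y-p^{-k}\log[1+T]$.

\subsection{Finitely ramified representations}

Let $\OO$ be the ring of integers of a finite extension of $\Qp$ that
contains the conjugates of $K$, and let $\FF$ be its residue field. A
\emph{coefficient ring} is a complete noetherian local $\OO$-algebra with
residue field $\FF$. Given a representation over $\FF$, we write $R^\square$
for its framed deformation ring, and $R^\lambda$ for Kisin's flat crystalline
quotient with regular Hodge--Tate weights $\lambda$ (\cite{K08}). Any
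coefficient ring that is a domain of characteristic $p$ embeds continuously
in some $\OO_F$, since it is dominated by a discrete valuation ring.

\begin{theo}\label{main2}
Let $R$ be a coefficient ring with a continuous injection $R \to \OO_F$, and
let $\rho : G_K \to \GL_n(R)$ be continuous. The following are equivalent.
\begin{enumerate}
\item The Sen polynomial of $\rho$ over $\OO_F$ is $Y^n$.
\item The representation $\rho$ is finitely ramified.
\item The map $R^\square \to R$ factors through some $R^\lambda$.
\item The representation $\rho$ is the base change of a representation over a
flat coefficient ring $\cR$, whose Sen polynomial is bounded on the generic
fibre of $\cR$.
\end{enumerate}
In (3), we can take $\lambda$ in a finite set that depends only on $K$ and
$n$.
\end{theo}

The proof takes up the rest of this section. We first express (2) in terms of
$(\phi,\Gamma)$-modules. Let $X=(1,\zeta_1,\zeta_2,\dots)-1 \in C^\flat$, let
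$v_X$ be the valuation with $v_X(X)=1$, and let $E^{\mathrm{sep}}$ be the
separable closure of $\Fp\dpar{X}$. We write $\phi_X$ for the Frobenius of
$C^\flat$, extended $R$-linearly. Let $H$ be either $H_L$, for a base
$(L,k)$, or the absolute Galois group of the cyclotomic $\Zp$-extension of
$K$. By \cite{W83}, $H$ is the absolute Galois group of the local field
$E=(E^{\mathrm{sep}})^H$, and the $G^u \cap H$ form its upper ramification
filtration up to renumbering. Let $\pi$ be a uniformizer of $E$.

Let $V=R^n$, and let $W$ run through the quotients of $V$ by open ideals of
$R$. Tensor products are over $\Fp$. Let
\[ D(W) = (W\otimes E^{\mathrm{sep}})^H, \qquad
D^+(W) = (W\otimes\OO_{E^{\mathrm{sep}}})^H, \qquad
D^+(V) = \varprojlim D^+(W). \]
A subset of $W\otimes C^\flat$ is \emph{$c$-generating} if its
$\OO_{C^\flat}$-span contains all the vectors of valuation $\geq c$. Suppose
that the columns of a matrix $Q$ form a $c$-generating basis of $D(W)$
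contained in $D^+(W)$. Then $v_X(Q^{-1}) \geq -c$, and the matrix
$\Phi=Q^{-1}\phi_X(Q)$ of Frobenius satisfies
\begin{equation}\label{height}
v_X(\Phi^{-1}) \geq -pc.
\end{equation}

\begin{lemm}\label{limit}
If all the $D^+(W)$ are $c$-generating, then there is $c'$ such that the
image of $D^+(V)$ in each $D^+(W)$ is $c'$-generating.
\end{lemm}

\begin{proof}
The image of each transition map $D^+(W') \to D^+(W)$ is a $c$-generating
lattice, so it contains $\pi^aD^+(W)$ if $v_X(\pi^a) \geq c$. By compactness,
so does the image of $D^+(V)$.
\end{proof}

\begin{prop}\label{finram}
The representation $\rho$ is finitely ramified if and only if
\begin{itemize}
\item[(a)] there is $c>0$ such that all the $D^+(W)$ are $c$-generating, and
\item[(b)] for every $a$, some $G^u$ acts trivially on $D^+(V)/\pi^a$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose for a moment that $G^u \cap H_{\Qp}$ acts trivially on $V$ for
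$u>k_0-1$, with $k_0$ large. Let $L'/\Qp$ be the Galois closure of the
splitting field of $W$, enlarged to contain $L$ if $H=H_L$. For
$k' \geq k_0$ and $N \gg 0$, lemma \ref{ram} applies to $L'_N$ and $k'$.
Indeed, an element of $G^u$ that fixes $\zeta_N$ is the product of an element
of $G^N$ and an element of $G^u \cap H_{\Qp}$. Let $E'$ be the field of norms
of $L'_\infty$. For each $a$, there are equivariant isomorphisms
$\OO_{E'}/X^a \simeq \OO_{L'_N}/(\zeta_N-1)^a$ for $N \gg 0$. Hence:
\begin{itemize}
\item[$(\dagger)$] the different of $E'/E$ is bounded independently of $W$,
and $G^{k'}$ acts trivially on $\OO_{E'}/X^{p^{k'-1}}$ for all
$k' \geq k_0$.
\end{itemize}

Assume that $\rho$ is finitely ramified. Then $(\dagger)$ holds, and (b)
follows since $D^+(W) \subset W\otimes\OO_{E'}$. Let $(x_i)$ be a basis of
$\OO_{E'}$ over $\OO_E$, with dual basis $(x_i^*)$ for the trace. If
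$w \in W$, then $w = \sum_i x_i^*\sum_{g \in \Gal(E'/E)}g(w\otimes x_i)$,
which proves (a).

Assume (a) and (b). We first bound the ramification of $W$ over $E$ by
Fontaine's method. Let $Q$ and $\Phi$ correspond to a basis of $D^+(W)$. The
row vectors $y$ such that $\phi_X(y)=y\Phi$ are the $\Fp$-combinations of the
rows of $Q$. They generate the splitting field $E_W$ of $W$ over $E$, and the
nonzero ones have valuation $\leq c$. Suppose that $E''/E$ is finite, and
that we have an $\OO_E$-algebra map
$\OO_{E_W} \to \OO_{E''}/(v_X \geq 3pc)$. Lift the image of a solution to
$y_0$. By \eqref{height}, $y \mapsto \phi_X(y)\Phi^{-1}$ is a contraction of
the ball $v_X(y-y_0) \geq 2pc$, which therefore contains a solution over
$E''$. Distinct solutions give disjoint balls, so $E_W$ embeds in $E''$. This
is Fontaine's property $(P_m)$, for an $m$ independent of $W$. By prop 1.5 of
\cite{F85}, it bounds the upper breaks of $E_W/E$ in terms of $m$.

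It follows that $G^u \cap H_{\Qp}$ acts trivially on $V$ for large $u$, so
$(\dagger)$ holds. Take $k'$ large, and $g \in G^{k'}$. By (b) and
$(\dagger)$, both $\rho(g)\otimes g$ and $1\otimes g$ fix the image of
$D^+(V)$ in $W\otimes\OO_{E'}$ up to valuation $\geq c'+1$, for every $W$.
The same is then true of $\rho(g)\otimes1$. Lemma \ref{limit} now implies
that $\rho(g)=1$ on $W$.
\end{proof}

\begin{proof}[Proof of (2)$\Rightarrow$(3)$\Rightarrow$(4)$\Rightarrow$(1) in
theorem \ref{main2}]
We use the following results of \cite{EG23}. Let $\cX$ be the stack over
$\operatorname{Spf}\OO$ of projective \'etale $(\phi,\Gamma)$-modules of rank
$n$. Its reduced substack is algebraic of finite type, and equidimensional of
dimension $[K:\Qp]n(n-1)/2$ (theorem 6.5.1). For each regular $\lambda$,
there is a closed substack $\cX^\lambda$ whose pullback to $R^\square$ is
given by $R^\lambda$, and whose special fibre is equidimensional of that same
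dimension (\S4.8). Every $\overline{\mathbf{F}}_p$-point of $\cX$ lies on
some $\cX^\lambda$ (theorem 6.4.4). Hence each irreducible component of
$\cX_{\mathrm{red}}$ lies in some $\cX^\lambda$, and finitely many $\lambda$
suffice.

Assume (2). The primes of dimension $\leq 1$ are dense in $\Spec R$, and only
finitely many $\lambda$ are involved. After normalizing a quotient and
enlarging $\OO$, it is therefore enough to treat $R=\FF\dcroc{T}$. Let $H$
correspond to the cyclotomic $\Zp$-extension, as in \cite{EG23}, and let
$\mathfrak{M}=D^+(V)$. It is compact and has no $T$-torsion, and
$\mathfrak{M}/T^a$ injects into $D^+(V/T^a)$. By prop \ref{finram} and lemma
\ref{limit}, the image is a $c'$-generating lattice. So $\mathfrak{M}$ is
finitely generated over the regular ring $(\OO_E\otimes\FF)\dcroc{T}$, and
$(T,\pi)$ is a regular sequence on it. It is therefore projective, of rank
$n$.

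By \eqref{height}, a fixed power of $\pi$ kills the cokernel of
$\phi_X^*\mathfrak{M} \to \mathfrak{M}$ modulo every $T^a$, and hence kills
this cokernel. By (b), the action of $\Gamma$ is continuous for the
$\pi$-adic topology. So $\mathfrak{M}[1/\pi]$ is an \'etale
$(\phi,\Gamma)$-module over the \emph{discrete} ring $R$. It defines a map
$\Spec R \to \cX$ whose completion is $\rho$. Since $R$ is a domain, this map
factors through a component of $\cX_{\mathrm{red}}$. This proves (3).

Clearly (3) implies (4). Assume (4). We can take $\cR$ to be a domain, finite
over a power series subring $\cR_0$ over $\OO$, with module generators $f_l$.
Let $\cR'$ be the integral closure of $\cR_0$ in a finite Galois extension of
its fraction field containing $\cR$, with group $\cG$. Let $A=\OO_{F^\sharp}$
for an untilt of $F$, and let $\bar\xi : \cR \to A/p$ be the map that defines
$\rho_j$. Lift $\bar\xi$ on $\cR_0$, and extend the lift to
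$\xi : \cR' \to A$. With indeterminates $Y_l$, the polynomial
$\prod_{g \in \cG}(Y-\sum_l g(f_l)Y_l)$ has coefficients in $\cR_0$ and
vanishes at $Y=\sum_l f_lY_l$. Hence
\[ \prod_{g \in \cG}\ \sum_l \big(\bar\xi(f_l)-\xi(g(f_l))\big)Y_l = 0
\quad\text{in } (A/p)[(Y_l)_l]. \]
By Gauss' lemma, some $\xi\circ g$ is congruent to $\bar\xi$ mod
$p^{1/|\cG|}$ on $\cR$. This gives representations $\rho'_j$ as in (2) of
theorem \ref{main1}, with bounded Sen polynomials. So the $a_i$ vanish at
every untilt of $F$, and they are zero.
\end{proof}

\subsection{Decompletion}

It remains to prove (1)$\Rightarrow$(2). We can assume that $R \neq \FF$.
Normalize the valuation $v_F$ so that its minimum on $\mathfrak{m}_R$ is $1$.
By Chevalley's lemma, $v_F$ defines the topology of $R$. Choose a topological
$\Fp$-basis $(z_i)$ of $R$ that is adapted to the filtration by $v_F$. The
elements of $R\hot C^\flat=\varprojlim_a R/\mathfrak{m}_R^a\otimes C^\flat$
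are then the formal series $\sum z_i\otimes c_i$. For $r>0$, let
\[ v_r\Big(\sum z_i\otimes c_i\Big) = \inf_i\,(r\,v_F(z_i)+v_X(c_i))
\in \mathbf{R}\cup\{\pm\infty\}. \]
Fix a base such that $\rho \equiv 1 \bmod \mathfrak{m}_R$ on $G_L$. From now
on $H=H_L$, so that $E=k_L\dpar{\pi}$, where $k_L$ is the residue field of
$L$. Let $\Delta=\gamma-1$, and note that $\Delta^{p^i}=\gamma^{p^i}-1$. As
in $(\dagger)$, lemma \ref{ram} carries over to $E/\Fp\dpar{X}$, with
$\eta=p^{k-1}$. In particular, $\Delta$ raises $v_X$ on $E$ by at least a
constant that is $>p^{k-1}$.

The following is an integral form of the overconvergence theorem of
\cite{Bel}.

\begin{prop}\label{overconv}
For $h$ large, there are $B \in \GL_n(R\hot E^{\mathrm{sep}})$ and
$U \in \GL_n(R\hot E)$, convergent for $v_h$, with $v_h(B-1) \geq 8p^k$ and
$v_h(U-1) \geq 8p^k$, such that $\rho(g)g(B)=B$ if $g \in H$ and
$\rho(g)g(B)=BU$ if $g \in G_L$ lifts $\gamma$.
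\end{prop}

\begin{proof}
The proof of prop \ref{tate} works with $S=\OO_E$, and with
$(1+X)^{p^{N-M}}$ in place of $\zeta_M$. It gives a projection
$(C^\flat)^H \to E$, with $\kappa=4p^{k-1}$. We apply it coefficientwise to
the series that converge for $v_h$. Averages exist because $(C^\flat)^H$ is
perfect. Since $v_h(\rho-1) \geq h$ on $G_L$, the second part of the proof of
prop \ref{exist} gives $B$ and $U$ for $h$ large, except that the entries of
$B$ are only known to be in $R\hot C^\flat$.

The operator $\Delta$ raises $v_h$ by at least $p^{k-1}$ on
$B\cdot(R\hot E)^n$. Let $y \in (W\otimes C^\flat)^H$ be the image of a
column of $B$. There is then a constant $\mu$ such that
$v_X(gy-y) \geq p^{k-1+i}+\mu$ for all $i$ and all $g \in 1+p^{k+i}\Zp$. This
says that $y$ is super-H\"older of level $k-1$. By coro 3.11 of \cite{BR22},
the vectors with this property are those of $\phi_X^{-1}(D(W))$. We now
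replace $(B,U,h)$ by $(\phi_X(B),\phi_X(U),ph)$.
\end{proof}

We fix such an $h$, with $2h/(p-1)$ a power of $p$.

\subsection{Monodromy at Gauss points}

We assume (1) of theorem \ref{main2} until the end of this section. Fix a
rational $r>2h$ and an embedding $k_L \to F$. Let $\Omega$ be the completion
of $F(\pi)$ for the Gauss valuation
$v_r(\sum a_i\pi^i) = \min(r\,v_F(a_i)+v_X(\pi^i))$, and let $\Omega_j$ be
the closure of $F(\pi^{p^j})$. The field $\Omega$ contains $E$, and $\gamma$
acts on it $F$-linearly and isometrically. On $\Omega_j$, the operator
$\Delta$ raises $v_r$ by more than $p^{k-1+j}$. We let $\gamma$ act
semilinearly on $\Omega^n$, with matrix $U$.

\begin{prop}\label{gap}
There is an integer $t \geq 1$, depending only on $L$, with the following
property. Let $j \geq 0$ and $m \in \Omega^n$, and let $d$ be the dimension
of the $\Omega_{j+t}$-span of the $\Delta^im$. Then one of the following
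holds:
\begin{enumerate}
\item $v_r(\Delta^im) \geq v_r(m)+(i-d)p^{k+j}$ for all $i \geq 0$;
\item $v_r(\Delta^im) \leq ip^{k+j-1}+O(1)$ as $i \to \infty$.
\end{enumerate}
\end{prop}

To prove this, we go back to characteristic zero. There are $0<\delta \leq 1$
and uniformizers $\varpi_N$ of $L_N$ such that
$v_p((\pi^{1/p^N})^\sharp/\varpi_N-1) \geq \delta$ for $N \gg 0$ (\S4.2 of
\cite{W83}). Let $\cH_N$ be the completed fraction field of
$W(\OO_F)\otimes_{W(k_L)}\OO_{L_N}$ for the Gauss valuation
\[ v_p\Big(\sum[a_i]\varpi_N^i\Big) =
\inf_i\Big(\frac{pr}{p-1}\,v_F(a_i)+v_p(\varpi_N^i)\Big). \]
These valuations are multiplicative, and compatible when $N$ varies
(chapter 1 of \cite{FF18}). We have $\cH_N=\cH_k\otimes_LL_N$. Using
\eqref{trace} term by term, we see that prop \ref{neck} applies to $\cH_N$,
with $l=N-k$ and $c=2$.

Let $\cH_\infty$ be the completion of $\cup_N\cH_N$. The field
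$\cH_\infty^\flat=\varprojlim_{y \mapsto y^p}\cH_\infty$ contains $F$ and
$E$. Let $\iota_N(y)=(y^{1/p^N})^\sharp$. For $N \gg 0$, the element
$\iota_N(\sum a_i\pi^i)$ equals $\sum[a_i^{1/p^N}]\varpi_N^i$, up to a
relative error of valuation $\geq \delta$. It follows that $\Omega$ embeds in
$\cH_\infty^\flat$, and that $v_p(\iota_N(y))=v_r(y)/e_N$. The map $\iota_N$
induces a $\gamma$-equivariant ring homomorphism
$\OO_\Omega \to \OO_{\cH_\infty}/p^\delta$. For $N-j \gg 0$, it sends
$\OO_{\Omega_j}$ into the image of $\OO_{\cH_{N-j}}$.

A \emph{$\gamma$-module} is a finite dimensional $\Omega$-vector space $M$
with a semilinear map $\gamma$ whose matrix $U_M$, in some basis, belongs to
$\GL_d(\OO_\Omega)$. For $N \gg 0$, choose $u_N \in \M_d(\OO_{\cH_N})$
congruent to $\iota_N(U_M)$ mod $p^\delta$. We say that $M$ is
\emph{quasi-unipotent} if there is $a$ such that the eigenvalues of
$\Nm(u_N)^{p^a}$ tend to $1$ as $N \to \infty$.

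\begin{lemm}\label{qunip}
This notion is independent of the choices. A $\gamma$-module is
quasi-unipotent if and only if its Jordan--H\"older factors are. The
$\gamma$-module $\Omega^n$ is quasi-unipotent.
\end{lemm}

\begin{proof}
Let $u'_N$ come from a second basis. After scaling by an element of $F$, the
matrix $g$ of the change of basis is integral. Let
$g_N \in \M_d(\OO_{\cH_N})$ lift $\iota_N(g)$. Then $v_p(\det g_N) \to 0$, so
that $u'_N \equiv g_N^{-1}u_N\gamma(g_N) \bmod p^{\delta/2}$ for $N \gg 0$.
By prop \ref{neck}, the difference between the characteristic polynomials of
$\Nm(u_N)$ and $\Nm(u'_N)$ tends to $0$. This proves the first claim. A
stable subspace meets a stable lattice in a direct summand, so we can use
block triangular matrices. This proves the second claim.

For the last one, we use the point $A=\OO_{\cH_k}$, $x(a)=[a]$. Take
$w \in F$ with $v_F(w)=1$, and let $\Lambda^+=\Lambda^0[\,[w^{1/p^N}]/c\,]$
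with $v_p(c)=2h/e_N$. For $N \gg 0$ this defines a setting, since
$r \geq 2h$. On the series that converge for $v_h$, let
\[ f_N\Big(\sum z_i\otimes c_i\Big) =
\sum[z_i^{1/p^N}]\otimes(c_i^{1/p^N})^\sharp \in \Lambda. \]
We have $v(f_N(y)) \geq v_h(y)/e_N$, because
$2\lfloor v_F(z)\rfloor \geq v_F(z)$ for $z \in R$. The map $f_N$ is Galois
equivariant, and on $\{v_h \geq 0\}$ it is a ring homomorphism up to
$\equiv_1$. Approximating term by term, we find $u_N \in \M_n(\Lambda_N)$
with $u_N \equiv_\delta f_N(U)$, whose image in $\M_n(\cH_N)$ lifts
$\iota_N(U)$.

The pairs $(f_N(B),u_N)$ form a regular sequence of frames for the $\rho_N$.
By theorem \ref{main1} and our assumption, $Q_{u_N} \to Y^n$. The logarithms
of the eigenvalues of $\Nm(u_N)$ over $\cH_N$ therefore tend to $0$. By
\eqref{nearone}, there is $a$ such that the $p^a$-th powers of these
eigenvalues lie in the disk where $\log$ is an isometry.
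\end{proof}

\begin{proof}[Proof of prop \ref{gap}]
Choose $t \geq 1$ with $p^{1-t} \leq \delta$. Let $\Omega'=\Omega_{j+t}$, and
let $M$ be the $\Omega'$-span of the $\Delta^im$. We can assume that
$m \neq 0$. Write $\Delta^dm=\sum_{l<d}a_l\Delta^lm$, and let
\[ \sigma = \min\Big(p^{k+j},\ \min_{l<d}\frac{v_r(a_l)}{d-l}\Big). \]
Take $z \in F$ with $v_r(z)=\sigma$, and let $M^+$ be the
$\OO_{\Omega'}$-lattice with basis $(z^{-l}\Delta^lm)_{l<d}$. Since $\Delta$
raises $v_r$ by more than $\sigma$ on $\Omega'$, the operator $z^{-1}\Delta$
preserves $M^+$, and it is linear on the reduction of $M^+$. If
$\sigma=p^{k+j}$, then $\Delta^im \in z^iM^+$ gives (1).

Suppose that $\sigma<p^{k+j}$. The reduction of $z^{-1}\Delta$ is then a
companion matrix that is not nilpotent, and $m$ is a cyclic vector for it.
Hence $v_r(\Delta^im)=i\sigma+O(1)$. We have $\sigma>0$, since $\Delta$
raises $v_r$ by at least $p^{k-1}$ on $\Omega^n$. To get (2), it is enough to
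show that $\sigma$ is a power of $p$.

The $\gamma$-module $\Omega\otimes_{\Omega'}M$ embeds in
$\Omega\otimes_{\Omega'}\Omega^n$. We have
$\Omega\otimes_{\Omega'}\Omega=\Omega[\eps]/\eps^{p^{j+t}}$, where
$1+\eps=(1+X)^{-1}\otimes(1+X)$, and
$\gamma(\eps) \equiv \eps \bmod \eps^2$. So $\Omega\otimes_{\Omega'}\Omega^n$
is a successive extension of copies of $\Omega^n$. By lemma \ref{qunip},
$\Omega\otimes_{\Omega'}M$ is quasi-unipotent.

We compute its monodromy in the basis of $M^+$. We can choose $u_N$ with
entries in $\cH_{N-j-t}$. Let $q=p^{N-j-t-k}$ and
$u'=u_N\gamma(u_N)\cdots\gamma^{q-1}(u_N)$, so that
$\Nm(u_N)=(u')^{p^{j+t}}$. The matrix of $\gamma^q=1+\Delta^q$ is $1+z^qZ$,
where $Z$ is integral and its reduction is not nilpotent. Hence
$u' \equiv 1+\iota_N(z)^q\iota_N(Z) \bmod p^\delta$, and $u'$ has an
eigenvalue $\mu_N$ with
\[ v_p(\mu_N-1) = \frac{q\sigma}{e_N} = \frac{\sigma\,p^{1-j-t-k}}{p-1}
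< \delta. \]
This valuation does not depend on $N$. By quasi-unipotence, the distance from
$\mu_N$ to a fixed finite group of $p$-power roots of unity tends to $0$. The
valuation is therefore $1/e_l$ for some $l \geq 1$, and $\sigma$ is a power
of $p$.
\end{proof}

\subsection{Frobenius descent}

Let $\mathbf{D}=\varprojlim D(W)=B\cdot(R\hot E)^n$. Since each $D(W)$ is
\'etale, $\mathbf{D}=\oplus_{a<p^j}(1+X)^a\phi_X^j(\mathbf{D})$. Let $\cA$ be
the ring of $y \in R\hot E$ such that $v_r(y)>-\infty$ for all $r>2h$. Its
elements converge for all these $v_r$. Let
\[ \cA_j=\cA\cap(R\hot E^{p^j}), \qquad \cD=B\cdot\cA^n, \qquad
\cD_j=\cD\cap\phi_X^j(\mathbf{D}). \]
We have $\cA=\oplus_{a<p^j}(1+X)^a\cA_j$. For rational $r>2h$, the basis $B$
gives a $\gamma$-equivariant map $\cD \to \prod_{k_L \to F}\Omega^n$, which
is isometric for $v_r$.

\begin{prop}\label{frob}
Let $d=np^t$. For all $j \geq 0$ and all rational $r>2h$:
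\begin{enumerate}
\item $\cD=\oplus_{a<p^j}(1+X)^a\cD_j$, and the projections lower $v_r$ by at
most $dp^{k+j}$;
\item $v_r(\Delta^im) \geq v_r(m)+(i-d)p^{k+j}$ for all $m \in \cD_j$ and
$i \geq 0$.
\end{enumerate}
\end{prop}

\begin{proof}
If (1) holds for $j$, then $\cD=\cA\otimes_{\cA_j}\cD_j$. The
$\Omega_j$-span of $\cD_j$ in $\Omega^n$ then has dimension $n$, which is
dimension $d$ over $\Omega_{j+t}$. To get (2) for $j$, we then only have to
exclude the second case of prop \ref{gap}. For $j=0$, it is excluded because
$\Delta$ raises $v_r$ on $\Omega^n$ by at least a constant that is
$>p^{k-1}$.

Assume (1) and (2) for $j$. Let $\nabla$ be the operator on
$\phi_X^j(\mathbf{D})$ that is multiplication by $a$ on
$(1+X)^{ap^j}\phi_X^{j+1}(\mathbf{D})$, for $0 \leq a<p$. Let
$\nabla_i=X^{-p^{k+j+i}}\Delta^{p^i}$. By prop 3.9 of \cite{BR22}, every
$y \in D(W)$ satisfies $v_X(\Delta^{p^i}y) \geq p^{k+i}-O(1)$, so that
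$\nabla_i(\phi_X^{j+1}y) \to 0$. In addition,
$\nabla_i((1+X)^{ap^j}) \to a(1+X)^{ap^j}$. Hence $\nabla_im \to \nabla m$
coefficientwise, for all $m \in \phi_X^j(\mathbf{D})$.

By (2), each $\nabla_i$ lowers $v_r$ by at most $dp^{k+j}$ on $\cD_j$. The
same is therefore true of $\nabla$, which preserves $\cD_j$. The projections
$1-(\nabla-a)^{p-1}$ lower $v_r$ by at most $(p-1)dp^{k+j}$, and (1) follows
for $j+1$.

If $m \in \cD_{j+1}$, then $\nabla_im \to 0$ coefficientwise, and this
sequence is bounded for $v_{r'}$ when $2h<r'<r$. Hence
$v_r(\Delta^{p^i}m)-p^{k+j+i} \to +\infty$. This excludes the second case of
prop \ref{gap} for $j+1$.
\end{proof}

\begin{proof}[Proof of (1)$\Rightarrow$(2) in theorem \ref{main2}]
We check (a) and (b) of prop \ref{finram}. Fix $r$ and $W$. There is a
constant $c_W$ such that the image in $W\otimes C^\flat$ of any
$m \in V\hot C^\flat$ has valuation $\geq v_r(m)-c_W$. Since
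$v_r(B^{-1}) \geq 0$, the $R$-multiples of the columns of $B$ are
$c_W$-generating. By (1) of prop \ref{frob}, they are
$\Fp\dcroc{X}$-combinations of vectors $\phi_X^j(y)$, with $y \in D(W)$ and
$v_X(\phi_X^j(y)) \geq -dp^{k+j}-c_W$.

Now apply $\phi_X^{-j}$. The vectors $y$ are $(c_W/p^j)$-generating, and they
have valuation $\geq -dp^k-c_W/p^j$. Taking $j$ large, we see that $D^+(W)$
is $(dp^k+2)$-generating. This constant does not depend on $W$, which proves
(a).

If $y \in D^+(V)$, then $\phi_X^j(y) \in \cD_j$ and
$v_r(\phi_X^j(y)) \geq 0$. By (2) of prop \ref{frob}, the image of
$\Delta^iy$ in $D^+(W)$ has valuation $\geq (i-d)p^k-c_W/p^j$ for all $j$.
Hence $\Delta^iy \in X^{(i-d)p^k}D^+(V)$. Taking for $i$ a large power of $p$
proves (b).
\end{proof}

\begin{rema}
The use of a cyclic vector in prop \ref{gap}, and the descent in prop
\ref{frob}, are modelled on the treatment by Christol and Dwork \cite{CD94}
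of radii of convergence and Frobenius antecedents of $p$-adic differential
modules.
\end{rema}

\section{Applications}

We apply theorem \ref{main2} first to families in characteristic zero, and
then to the geometry of mod $p$ deformation spaces.

\subsection{Families with bounded Sen weights}

Whether the weights of a family are bounded can be read off from its reduced
special fibre.

\begin{theo}\label{bounded}
Let $\cR$ be a flat coefficient ring, and let $\rho : G_K \to \GL_n(\cR)$ be
continuous. The following are equivalent.
\begin{enumerate}
\item The Sen weights of the specializations of $\rho$ in characteristic zero
are bounded.
\item The reduction of $\rho$ to $(\cR/p)_{\mathrm{red}}$ is finitely
ramified.
\item Each reduced irreducible component of $\Spec\cR/p$ maps into some
$\Spec R^\lambda$.
\end{enumerate}
\end{theo}

\begin{proof}
Theorem \ref{main2} gives (1)$\Rightarrow$(2)$\Leftrightarrow$(3). Assume
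(2), and let $I$ be the radical of $p\cR$. Take $m \geq 1$ with
$I^{p^m} \subset p\cR$, and $k \geq 2$ such that $G^u \subset G_K$ and
$\rho(G^u) \equiv 1 \bmod I$ for $u>k-1$. Consider a specialization
$\cR \to A$, where $A$ is the ring of integers of a $p$-adic field, and let
$w$ generate $IA$. The representation mod $w$ is split by a base $(L,k)$.
Prop \ref{exist} applies with $s=1$, $\alpha=p^{-m}$ and $N=k+m+4$. The Sen
polynomial is then $p^{-N}*Q_u$. The bound for $Q_u$ in (1) of prop
\ref{unique} depends neither on $A$ nor on $L$.
\end{proof}

\subsection{The Hitchin map}

Let $R$ be a coefficient ring that is an $\FF$-algebra, and let
$\rho : G_K \to \GL_n(R)$ be continuous. Let $Z$ be the set of primes
$\mathfrak{p}$ such that $\rho \bmod \mathfrak{p}$ is finitely ramified. By
theorem \ref{main2}, it is the preimage of a finite union of closed sets
$\Spec R^\lambda$, and a continuous map $R \to \OO_F$ has Sen polynomial
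$Y^n$ if and only if its kernel is in $Z$. Let $D=[K:\Qp]\,n(n+1)/2$.
Enlarging $\FF$ is harmless, so the next two statements contain theorem C.

\begin{theo}\label{hitchin}
We have $\dim R \leq \dim Z+D$. Suppose that equality holds, and let
$P=Y^n+\sum a_iY^{n-i}$ with $a_i \in K\otimes_{\Qp}\Bp(\OO_F)^{\phi=p^i}$.
Then there are a complete algebraically closed extension $F'$ of $F$, and a
continuous map $R \to \OO_{F'}$, that send $P_\rho$ to $P$.
\end{theo}

We use the following facts from chapters 4 and 6 of \cite{FF18}. The elements
of $\Bp(\OO_F)^{\phi=p}$ are the $\log[1+z]$ with $v_F(z)>0$. A nonzero one
vanishes at exactly one closed point of the curve, which determines it up to
$\Qp^\times$. Every element of $\Bp(\OO_F)^{\phi=p^i}$ is a product of $i$ of
them. The next lemma says that the vanishing of a section of $\OO(i)$ imposes
at most $i$ conditions.

\begin{lemm}\label{conn}
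Let $\mathcal{U}$ be the Berkovich spectrum of a reduced strictly affinoid
$F$-algebra $S$. Let $s_\nu \in \Bp(S^\circ)^{\phi=p^{i_\nu}}$, with
$1 \leq i_\nu \leq n$, be finitely many elements that vanish at
$y_0 \in \mathcal{U}(F)$. Let $Z_0$ be the connected component of $y_0$ in
their common zero locus. Then $Z_0$ is compact, and every neighbourhood of
$Z_0$ contains an irreducible Zariski closed subset of $\mathcal{U}$ of
dimension $\geq \dim_{y_0}\mathcal{U}-\sum i_\nu$.
\end{lemm}

\begin{proof}
Choose pairwise nonproportional $t_0,\dots,t_n \in \Bp(\OO_F)^{\phi=p}$, and
an untilt $C_l$ of $F$ at which $t_l$ vanishes. Untilting the completed
perfection of $S$ over $C_l$ gives a point of $S^\circ$. Let $f_{\nu,l}$ be
the value of $s_\nu$ at this point. Then $|f_{\nu,l}|$ is a continuous
function on $\mathcal{U}$. For $\eps \geq 0$, let $Y_\eps$ be the connected
component of $y_0$ in the compact set where $|f_{\nu,l}| \leq \eps$ for all
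$\nu$ and all $1 \leq l \leq i_\nu$.

If $y \in Y_0$, then $s_\nu(y) \in \Qp\cdot t_1\cdots t_{i_\nu}$. So
$|f_{\nu,0}|$ takes countably many values on $Y_0$, and it vanishes only
where $s_\nu$ does. Since $Y_0$ is connected, this function is zero on $Y_0$.
Hence $Y_0=Z_0$. A decreasing intersection of compact connected sets is
connected, so $\cap_{\eps>0}Y_\eps=Z_0$. Any neighbourhood of $Z_0$ therefore
contains some $Y_\eps$, with $\eps \in |F^\times|$.

By Scholze's approximation lemma (coro 6.7 of \cite{S12}), each inequality
$|f_{\nu,l}| \leq \eps$ is equivalent to an inequality
$|g_{\nu,l}| \leq \eps'$, with $g_{\nu,l}$ in the completed perfection of
$S$. After approximating and raising to a power of $p$, we can take
$g_{\nu,l} \in S$. Consider the closed subset defined by the $\sum i_\nu$
equations $g_{\nu,l}=g_{\nu,l}(y_0)$. One of its irreducible components
through $y_0$ has the required dimension. It is connected, so it lies in
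$Y_\eps$.
\end{proof}

\begin{proof}[Proof of theorem \ref{hitchin}]
Dividing $R$ by $\dim Z$ suitable elements, we can assume that $Z$ is the
closed point. We must show that $\dim R \leq D$, and that $P$ is attained if
$\dim R \geq D$. Write $R=\FF\dcroc{w_1,\dots,w_s}/I$, and embed $\FF$ in
$F$. Let $\mathcal{U}$ be the reduced zero set of $I$ in a closed polydisk
over $F$ of radius $r_0 \in |F^\times|$, with $r_0<1$. Its dimension at the
origin is $\dim R$. Let $\partial\mathcal{U}$ be the compact subset where
$\max|w_i|=r_0$. A basis of $K$ over $\Qp$ turns the coefficients of $P_\rho$
into sections $s_\nu$ with $\sum i_\nu=D$. By theorem \ref{main2}, their only
common zero on $\mathcal{U}$ is the origin.

By lemma \ref{conn}, there is a Zariski closed subset of dimension
$\geq \dim R-D$ that does not meet $\partial\mathcal{U}$. The $w_i$ have
spectral norm $<r_0$ on this subset, so it is finite. This proves the
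inequality.

Suppose that $\dim R=D$. Write the components of $P$ as
$\log[1+z_\nu]\cdot c_\nu$, with $c_\nu \in \Bp(\OO_F)^{\phi=p^{i_\nu-1}}$.
Let $\mathcal{V}$ be the closed unit disk over $F$, with coordinate $\tau$.
On $\mathcal{U}\times\mathcal{V}$, consider the sections
\[ s'_\nu = s_\nu-p^{ji_\nu}\log[1+\tau z_\nu]\cdot c_\nu, \]
which vanish at the origin. With the notation of the proof of lemma
\ref{conn}, the function $\max_{\nu,\,0 \leq l \leq n}|f_{\nu,l}|$ attached
to the $s_\nu$ has a positive lower bound on $\partial\mathcal{U}$. So for
$j$ large, the $s'_\nu$ have no common zero on
$\partial\mathcal{U}\times\mathcal{V}$.

Apply lemma \ref{conn} to the $s'_\nu$. Every small enough neighbourhood of
$Z_0$ contains a Zariski closed subset of dimension $\geq 1$ that does not
meet $\partial\mathcal{U}\times\mathcal{V}$. Such a subset is finite over
$\mathcal{V}$, so it surjects onto $\mathcal{V}$ and meets $\{\tau=1\}$. By
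compactness, $Z_0$ meets $\{\tau=1\}$ as well. This gives a map
$R \to \OO_{F'}$ with Sen polynomial $p^j*P$, and we compose it with
$\phi^{-j}$.
\end{proof}

\begin{coro}\label{univ}
Let $\Spec R$ be an irreducible component of the special fibre of
$R^\square$. Then $\dim R=n^2+[K:\Qp]n^2$, the locus $Z$ has dimension
$\dim R-D$, and the Hitchin map of $R$ is surjective in the sense of theorem
\ref{hitchin}.
\end{coro}

\begin{proof}
Obstruction theory and the local Euler characteristic formula give a
presentation $R^\square=\OO\dcroc{x_1,\dots,x_a}/(f_1,\dots,f_b)$ with
$a-b=n^2+[K:\Qp]n^2$. So $\dim R \geq a-b$. By theorem 3.3.8 of \cite{K08},
the special fibre of a nonzero $R^\lambda$ has dimension
$n^2+[K:\Qp]n(n-1)/2=a-b-D$. Hence $\dim Z+D \leq a-b$, and equality holds in
theorem \ref{hitchin}.
\end{proof}

\begin{rema}
In particular, $R^\square$ is a flat complete intersection over $\OO$. This
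statement is due to B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP}, whose
proof goes through pseudocharacters. Together with the lifting argument used
for (4)$\Rightarrow$(1) in theorem \ref{main2}, it shows that the limit
formula (2) of theorem \ref{main1} determines the Sen polynomial of every
$\OO_F$-valued point of $R^\square$.
\end{rema}

We have constructed a spectral curve, but no operator. Is $P_\rho$ the
characteristic polynomial of a natural Higgs field
$\mathcal{E} \to \mathcal{E}(1)$ on the Fargues--Fontaine curve?

\end{document}
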